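# Anisotropic Inflation and the Nonlinear Stability of Four Large Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that inflation of three spatial dimensions, with $d$ extra dimensions of constant size, is an attractor of the full $(4+d)$-dimensional Einstein equations for every $d\ge2$. No symmetry is imposed on the perturbations and no Kaluza-Klein mode is discarded. The internal space is a product of two- and three-spheres wrapped by form fields, which obey the dominant energy condition. If the radion potential has a nondegenerate minimum of positive energy, all nearby initial data with the same fluxes develop into future complete spacetimes whose internal geometry relaxes exponentially. Apart from the degenerate case, this condition is also necessary. The value $d=1$ is excluded by the null energy condition. With an inflaton added, we obtain open sets of inhomogeneous solutions that pass through a long but finite inflationary stage and keep their extra dimensions small forever.

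## I. Introduction

If space has more than three dimensions, inflation must have enlarged three of them and left the others alone. A solution of Einstein's equations with this behavior explains little unless its neighbors behave in the same way. These neighbors are inhomogeneous, both in the directions that inflate and in those that do not. The second kind of inhomogeneity is the dangerous one, because the expansion never stretches it.

Armendáriz-Picón and Duvvuri [1] proposed that a self-interacting $d$-form along the extra dimensions produces the required anisotropy. They found inflationary attractors with nearly static flat or negatively curved internal spaces, while their positively curved solutions were unstable. The attractor property was obtained for homogeneous fields. As we shall see, it does not survive perturbations that depend on the internal coordinates.

Here we establish the attractor property with no restriction on the form of the perturbations, and beyond perturbation theory. We keep the idea of wrapping the internal space with forms, but take the forms to be closed and the curvature to be positive. For a family of internal spaces that includes every dimension $d\geq 2$, one inequality, Eq. (7) below, then decides nonlinear stability.

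The backgrounds themselves are the flux compactifications of [2,3]. Their linear spectrum is known for a single sphere [4,5] and for products of spheres of equal dimension [6]. In particular, Brown and Dahlen [6] showed that products of two-spheres, or of three-spheres, have no shape instabilities. Corman, East and Johnson [7] followed the nonlinear evolution numerically, for fields that depend on time and one internal angle.

Existing nonlinear theorems concern different situations. Those of Friedrich and Ringström [8] apply when all directions inflate. With a compact factor, stability is known for Minkowski space times a circle [9], and for Minkowski space of high dimension times a space of special holonomy [10]. It is also known for the Milne universe times a torus, under torus-invariant perturbations [11]. A semilinear model problem on Milne space times a Ricci-flat space was solved recently [12]. None of these compactifications inflates. To our knowledge, the result below is the first nonlinear stability theorem without symmetry for an inflating universe with static extra dimensions.

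Our method combines a decay estimate that loses derivatives with an energy estimate that allows growth. Hintz and Vasy [13] used this strategy in the expanding region of Kerr-de Sitter space, where the late-time dynamics reduces to finitely many ordinary differential equations. In our problem an infinite tower of interacting modes remains at late times. We control it with a variant of DeWitt's background gauge [14], modified in the spirit of [8,13].

Section II introduces the model, and Section III states the theorem. The proof occupies Section IV. Section V treats the end of inflation, Section VI gives examples, and Section VII discusses the scope of the result.

## II. The Model

Let us first see why the matter of [1] has to be changed. Its Lagrangian is $-\frac12|dA|^2-W(A^2)$, and its field equation implies $\nabla_M(W'A^{M\cdots})=0$. Consider a short longitudinal wave along an internal direction, $\delta A=d\chi(t,y^1)\wedge dy^2\wedge\dots\wedge dy^d$. The terms with two derivatives are

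$$
-W'\,\partial_t^2\chi+(W'+2A^2W'')\,\partial_1^2\chi=0. \tag{1}
$$

The mixing with the metric involves one derivative fewer. For the interaction used in [1], $W=W_0+W_1(A^2)^{-1/2}$ with $W_1>0$, we have $W'<0$ and $W'+2A^2W''=-2W'$. The wave is therefore a ghost, and it grows at $\sqrt2$ times its wavenumber. Related instabilities are familiar from vector and form inflation [15].

We shall instead require the null energy condition. On the product of de Sitter space with a compact space $K$, the Ricci tensor along the null vector $\partial_t+e$, with $e$ tangent to $K$, equals $\mathrm{Ric}_K(e,e)-3H^2$. Hence $K$ must have positive Ricci curvature (see [16]), and in particular $d\ge2$.

### A. Higher-dimensional equations

We take space to be $T^3\times K$, where

$$
K=S^{q_1}\times\dots\times S^{q_L},\qquad q_I\in\{2,3\},\qquad \sum_I q_I=d .
$$

Every $d\geq2$ arises in this way. For each sphere we introduce a closed $q_I$-form $F_I$, with action

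$$
S=\frac12\int d^{4+d}x\sqrt{-g}\,\Big[R-2\Lambda-\sum_I|F_I|^2-(\partial\phi)^2-2V(\phi)\Big]. \tag{2}
$$

The inner product of forms is normalized so that a Riemannian volume form has unit norm. We assume $V\ge0$, $V(0)=0$ and $V''(0)>0$. The scalar is needed only in Section V and may otherwise be omitted. The field equations are

$$
\begin{gathered}
R_{MN}=\partial_M\phi\,\partial_N\phi+\sum_I i_MF_I\cdot i_NF_I+\frac{g_{MN}}{d+2}\Big[2\Lambda+2V-\sum_I(q_I-1)|F_I|^2\Big],\\
\nabla^MF_{I\,M\cdots}=0,\qquad \Box\phi=V',
\end{gathered}\tag{3}
$$

where $i_M$ denotes contraction on the first index. Indices $\mu,\nu$ are four-dimensional, $i,j$ refer to $T^3$, and $m,n$ are internal.

Let $G$ be the product of round metrics of radii $b_I$, with volume forms $\mathrm{vol}_I$. The configuration

$$
\bar g=-dt^2+a^2\delta_{ij}dx^idx^j+G,\qquad a=a_0e^{Ht},\qquad \bar F_I=f_I\,\mathrm{vol}_I,\qquad\phi=0 \tag{4}
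$$

solves Eqs. (3) provided that, with $\kappa\equiv3H^2$,

$$
r_I\equiv\frac{q_I-1}{b_I^2}=\kappa+f_I^2,\qquad 2\Lambda=(d+2)\kappa+\sum_I(q_I-1)f_I^2. \tag{5}
$$

Throughout, $H>0$, $f_I>0$ and $a_0\geq1$.

### B. Dimensionally reduced action

Rescale the volume of each sphere by $e^{v_I}$ at fixed flux, and put $v_{\rm tot}=\sum_I v_I$. In the four-dimensional Einstein frame the Lagrangian is proportional to

$$
\begin{gathered}
R^{(4)}-\sum_I\frac{(\partial v_I)^2}{q_I}-\frac12(\partial v_{\rm tot})^2-(\partial\phi)^2-U(v)-2e^{-v_{\rm tot}}V(\phi),\\
U=e^{-v_{\rm tot}}\Big[2\Lambda+\sum_I\big(f_I^2e^{-2v_I}-q_Ir_Ie^{-2v_I/q_I}\big)\Big].
\end{gathered}\tag{6}
$$

By Eq. (5), $v=0$ is a critical point of the radion potential, with $U(0)=2\kappa$ and

$$
\partial_I\partial_JU=\frac{4c_I}{q_I}\,\delta_{IJ}-2\kappa,\qquad c_I\equiv(q_I-1)f_I^2-\kappa .
$$

This is a diagonal matrix minus one of rank one. It is positive definite exactly when

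$$
c_I>0\ \text{ for all } I,\qquad\text{and}\qquad \sum_I\frac{q_I\,\kappa}{c_I}<2 . \tag{7}
$$

The condition holds whenever the spheres are sufficiently small compared with the Hubble radius.

## III. Inflationary solutions

We now consider general fields with the same fluxes, $g=\bar g+h$ and $F_I=\bar F_I+dB_I$. Four-dimensional tensor components refer to the frame $(\partial_t,\,a^{-1}\partial_i)$ unless stated otherwise. We write $\|\cdot\|_k$ for the $L^2$ Sobolev norm of order $k$ of these components on $T^3\times K$, computed with the fixed metric $\delta+G$.

Initial data consist of the spatial metric, the extrinsic curvature, the spatial parts of the $B_I$, the electric fields, and $\phi$ with its normal derivative. They are assumed to be smooth and to satisfy the Einstein and Gauss constraints.

**Theorem.** *Suppose that Eq. (7) holds. There is a rate $\sigma>0$ and, for each $k\geq1$, there are constants $k_1,\epsilon_0,C$, all independent of $a_0\geq 1$, with the following property. Let the data at $t=0$ differ from those of (4) by at most $\epsilon\le\epsilon_0$ in the norm $\|\cdot\|_{k_1+1}$. Then the solution of Eqs. (3) exists on $[0,\infty)\times T^3\times K$, and its causal geodesics are future complete. There is a metric $\gamma_{ij}(x)$ on $T^3$, with $\|\gamma-\delta\|_k\le C\sqrt\epsilon$, such that*

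$$
\big\|g-(-dt^2+a^2\gamma_{ij}dx^idx^j+G)\big\|_k+\sum_I\|F_I-\bar F_I\|_{k-1}+\|\phi\|_k\le C\sqrt\epsilon\;e^{-\sigma t/2}. \tag{8}
$$

Thus exactly three dimensions become large, and the internal space returns to the same size and shape everywhere. The metric $\gamma$ records the usual frozen superhorizon perturbations.

The hypothesis is sharp except when the Hessian of $U$ is degenerate. If the Hessian has a negative eigenvalue, the homogeneous equations that follow from (6) have an unstable manifold at $v=0$. Solutions on it start arbitrarily close to (4) and move a fixed distance away. Since $|F_I|^2=f_I^2e^{-2v_I}$ is a scalar, Eq. (8) then fails in any coordinates.

## IV. Perturbations

We shall use local existence, continuation and Cauchy stability for quasilinear wave equations, together with the Sobolev, Moser and interpolation inequalities [17].

### A. Choice of gauge

Let $\langle\cdot\rangle$ denote the average over $(K,G)$ at fixed $t$ and $x$. Let $\hat\nabla$ be the connection with the Christoffel symbols of $\bar g$, except that, in coordinates, $\hat\Gamma^0_{ij}=H\langle g_{ij}\rangle$. Define a vector $u_I$ tangent to the $I$-th sphere by writing the restriction of $B_I$ to that sphere as $i_{u_I}\mathrm{vol}_I$. Our gauge functions are

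$$
\Upsilon^P=g^{MN}\big(\Gamma^P_{MN}-\hat\Gamma^P_{MN}\big)-2\sum_If_Iu_I^P,\qquad \Omega_I=g^{MN}\hat\nabla_MB_{I\,N\cdots}. \tag{9}
$$

In Eqs. (3) we replace $R_{MN}$ by $R_{MN}-\nabla_{(M}\Upsilon_{N)}$ and add $d\Omega_I$ to the left side of the form equation. Every component of $\Psi=(h,B_I,\phi)$ then has principal part $g^{MN}\partial_M\partial_N$. With $D_A=(a^{-1}\partial_i,\nabla_m)$, where $\nabla_m$ is the connection of $G$, the system becomes

$$
\ddot\Psi-2\mathsf g^{A}(\Psi)D_A\dot\Psi-\mathsf g^{AB}(\Psi)D_AD_B\Psi=\mathcal N . \tag{10}
$$

Here $\mathsf g^A(0)=0$ and $\mathsf g^{AB}(0)$ is the inverse of $\delta+G$. The term $\mathcal N$ is a smooth function of $\Psi$, $\dot\Psi$, $D\Psi$, and of $\langle h_{ij}\rangle$ and its first frame derivatives. It vanishes on the background and has no explicit dependence on $t$, $x$ or $a_0$. Averaging is bounded on every Sobolev space and occurs only in $\mathcal N$, so the usual local theory applies.

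At $t=0$ we set $h_{0M}=0$ and $B_{I\,0\cdots}=0$. We fix their time derivatives by requiring that $\Upsilon$ and the spatial part of $\Omega_I$ vanish. This gives $\|\Psi(0)\|_{k_1+1}+\|\dot\Psi(0)\|_{k_1}\le C\epsilon$.

The resulting solution of (10) solves the original equations. Indeed, $d\Omega_I$ is closed, and the modified form equation shows that it is co-closed. Initially its spatial part vanishes by construction and its normal part by the Gauss constraint. Uniqueness for the source-free Maxwell equations gives $d\Omega_I=0$. For $q_I=2$ this also gives $\Omega_I=0$. The matter equations now hold, so the Bianchi identity yields $\Box\Upsilon_N+R_N{}^M\Upsilon_M=0$. The Einstein constraints give $\dot\Upsilon=0$ initially, and hence $\Upsilon=0$ everywhere.

Two kinds of components will not decay. One is $\langle h_{ij}\rangle$. The other consists of the axions $B_I=\theta_{IJ}(t,x)\,\mathrm{vol}_J$ with $q_I=3$ and $q_J=2$. We call these components the moduli, and denote by $\Pi$ the $L^2(K)$ projection onto them.

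The definitions (9) are covariant under linear changes of the $x^i$ and invariant under constant shifts of the axions. Consequently, *every small constant value of the moduli solves (10) and the gauge conditions, and is carried to $\Psi=0$ by a symmetry of the local equations.* This is the purpose of the average in $\hat\nabla$.

### B. Linearized equations

Let $\Delta=-\Box+\dots$ be the Lichnerowicz operator of $\bar g$, and let $C_N=\nabla^Mh_{MN}-\frac12\nabla_Nh^M{}_M$. To first order,

$$
\delta R_{MN}=\tfrac12\Delta h_{MN}+\nabla_{(M}C_{N)},\qquad \Upsilon_N=C_N-2\sum_If_Iu_{IN}+H\langle h_{ii}\rangle\,\delta^0_N . \tag{11}
$$

Fix a sphere $I$. From now on $m,n$ are tangent to it and $\alpha$ is any index that is not. Let $h_I$ be the trace of $h$ on this sphere, and $\omega_{I\alpha}$ the restriction of $i_\alpha B_I$ to it. On the sphere we define an operator and its adjoint by

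$$
(\operatorname{curl}\omega)_n=d\omega\cdot i_n\mathrm{vol}_I,\qquad (\operatorname{curl}^\dagger\xi)_{\cdots}=\nabla^m\xi^n\,(\mathrm{vol}_I)_{mn\cdots}.
$$

We also set

$$
s_I\equiv\delta|F_I|^2=2f_I\nabla^mu_{Im}-f_I^2h_I,\qquad \Sigma\equiv\frac1{d+2}\sum_I(q_I-1)s_I . \tag{12}
$$

The variation of $i_MF_I\cdot i_NF_I$ has $mn$ components $f_I^2h_{mn}+s_IG_{mn}$ and $\alpha n$ components $f_I[\nabla_\alpha u_{In}-(\operatorname{curl}\omega_{I\alpha})_n]$. Its other components vanish. The last term of Einstein's equation varies by $\kappa h_{MN}-\Sigma\bar g_{MN}$. The modified form equation becomes

$$
\Delta B_{P_2\cdots P_q}+C^Q\bar F_{QP_2\cdots P_q}+\sum_{l=2}^{q}\nabla^Mh^Q{}_{P_l}\,\bar F_{MP_2\cdots Q\cdots P_q}=0,
$$

where $Q$ replaces $P_l$. If all the $P_l$ lie on the sphere, the sum equals $(\nabla^nh_I-\nabla_mh^{mn})\bar F_{nP_2\cdots P_q}$.

We eliminate $C_N$ using $\Upsilon=0$. The terms $\nabla_\alpha u_{In}$ cancel, leaving

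$$
\Delta h_{\mu\nu}=2\kappa h_{\mu\nu}-2\Sigma\,\bar g_{\mu\nu}+2H\nabla_{(\mu}\big(\langle h_{ii}\rangle\nabla_{\nu)}t\big), \tag{13a}
$$

$$
\Delta h_{\alpha n}=2\kappa h_{\alpha n}-2f_I(\operatorname{curl}\omega_{I\alpha})_n-2f_J(\operatorname{curl}\omega_{Jn})_\alpha, \tag{13b}
$$

$$
\Delta\omega_{I\alpha}=-f_I\operatorname{curl}^\dagger h_{\alpha\,\cdot}\,, \tag{13c}
$$

$$
\Delta h_{mn}=2r_Ih_{mn}-4f_I\nabla_{(m}u_{n)}+2(s_I-\Sigma)G_{mn}, \tag{13d}
$$

$$
\Delta u_n=-2f_I^2u_n+f_I(\nabla^mh_{mn}-\nabla_nh_I). \tag{13e}
$$

Here $u=u_I$, and the last term in (13b) is present only if $\alpha$ lies on another sphere $J$. The remaining components of $B_I$ obey $\Delta B_I=0$, and the scalar obeys $\Delta\phi=-V''(0)\phi$.

We shall need these equations only for fields independent of $x$. Split $\Delta=\Delta_4+\sum_I\Delta_I$, and put $\mathcal T=\partial_t^2+3H\partial_t$. On such fields $\nabla_0=\partial_t$ and $\nabla_i=H\mathsf K_i$, where the $\mathsf K_i$ generate boosts. Thus $-\Box_4=\mathcal T-H^2\mathsf K_i\mathsf K_i$. The curvature term in $\Delta_4$ is $H^2$ times the Lorentz Casimir $\mathsf K_i\mathsf K_i+j(j+1)$, where $j$ is the spin under spatial rotations. Hence $\Delta_4=\mathcal T+j(j+1)H^2$.

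Apart from the last term of (13a), which affects only $\langle h_{\mu\nu}\rangle$, the system therefore reads

$$
\big[\mathcal T+j(j+1)H^2+\mathcal M\big]\psi=0 . \tag{14}
$$

The mass operator $\mathcal M$ acts on $K$ alone.

### C. The mass operator

The operator $\mathcal M$ commutes with each $\Delta_I$. We work on a joint eigenspace, with eigenvalues $\lambda_I$ and $\lambda=\sum_I\lambda_I$. The spectra on a sphere are (see [6]):

- Scalars have $\lambda_I=\ell(\ell+q_I-1)/b_I^2$, with $\ell\geq0$.
- Transverse vectors have $\lambda_I\ge2r_I$, with equality only for Killing vectors.
- Transverse traceless tensors have $\lambda_I>2r_I$.

The inequality $c_I>0$ says that $(q_I-1)r_I>q_I\kappa$. The first scalar eigenvalue $q_Ir_I/(q_I-1)$ therefore exceeds $9\kappa/4$, and so *every nonzero $\lambda_I$ exceeds $2\kappa$*. We need all eigenvalues $m^2$ of $\mathcal M$, including those of unphysical modes.

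*Mixed components.* Equations (13b) and (13c) give one block for each pair of factors of spacetime. On a block, $\mathcal M$ is symmetric for the $L^2$ norm $|h|^2+2\sum|\omega_I|^2$. Its quadratic form is

$$
Q=(\lambda-2\kappa)|h|^2+\sum_I\big(4f_I\,\omega_I\cdot\operatorname{curl}^\dagger h+2\lambda|\omega_I|^2\big),
$$

where the sum runs over the one or two spheres involved.

If $h=0$, then $Q$ is positive unless $\lambda=0$. Otherwise, note that $\operatorname{curl}^\dagger$ annihilates gradients, while on transverse vectors $|\operatorname{curl}^\dagger h|^2=\lambda_I|h|^2$ and $2f_I^2\le\lambda_I-2\kappa$. Minimizing over the $\omega_I$ gives

$$
\lambda Q\ge\Big[\lambda(\lambda-2\kappa)-\sum_I\lambda_I(\lambda_I-2\kappa)\Big]|h|^2\ge0 . \tag{15}
$$

For $Q$ to vanish, only one sphere can be involved, $h$ must be transverse, and $\lambda=\lambda_I=2r_I$. This is the massless gauge field of a Killing vector.

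*Internal tensors and vectors.* We turn to (13d) and (13e), dropping the label $I$ on $q,f,r,b$ and on the amplitudes. Transverse traceless tensors have $m^2=\lambda-2r>0$. For a transverse vector harmonic $\xi$, put $h_{mn}=2\zeta\nabla_{(m}\xi_{n)}$ and $u=\eta\,\xi$. On $(\zeta,\eta)$,

$$
\mathcal M=\begin{pmatrix}\lambda-2r&2f\\ f(\lambda_I-2r)&\lambda+2f^2\end{pmatrix}.
$$

If $\lambda_I>2r$, the off-diagonal entries are positive, so the eigenvalues are real. The trace is positive and the determinant is at least $\lambda(\lambda-2r)>0$, so both eigenvalues are positive. If $\xi$ is Killing, only $\eta$ is present and $m^2=\lambda+2f^2$.

*Internal scalars.* Let $Y$ be a product of spherical harmonics of degrees $\ell_I$. On each sphere write

$$
h_{mn}=P\,Y G_{mn}+2E\,\nabla_m\nabla_nY,\qquad u_n=(Z+fE)\nabla_nY .
$$

Since $\nabla^m\nabla_m\nabla_nY=(r-\lambda_I)\nabla_nY$, the amplitudes for $\ell_I\ge2$ satisfy

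$$
\begin{gathered}
\Delta P=2rP+2(s-\Sigma),\qquad \Delta Z=-(q-1)fP,\qquad \Delta E=2\kappa E-2fZ,\\
s=-2f\lambda_IZ-qf^2P,
\end{gathered}
$$

where now $\Delta=\Delta_4+\lambda$. For $\ell_I=0$ only $P$ is present. For $\ell_I=1$ we have $\nabla_m\nabla_nY=-YG_{mn}/b^2$. The independent amplitudes are then $s$ and $\tilde P=P-2E/b^2$, and $\Delta\tilde P=2\kappa\tilde P+2(s-\Sigma)-2s/q$.

Put $w=\Sigma-s$ and $e=(q-1)\lambda_I-qr$. Note that $e=0$ for $\ell_I=1$ and $e>0$ for $\ell_I\geq2$. We obtain the closed system

$$
\begin{aligned}
\ell_I=0:&\quad\Delta s=2rs+2qf^2w,\\
\ell_I=1:&\quad\Delta s=2qf^2w,\\
\ell_I\ge2:&\quad\Delta s=2qf^2w+2f^2eP,\qquad\Delta P=2rP-2w .
\end{aligned}\tag{16}
$$

The variables $E$, $\tilde P$ and $h_{\mu\nu}$ do not feed back into it. They contribute the eigenvalue $m^2=\lambda-2\kappa$, which is positive except for $\langle h_{\mu\nu}\rangle$.

Now let $z$ be an eigenvalue of $\Delta$ in (16), so that $m^2=\lambda-z$. Suppose that $z$ is either non-real, or real with $z\ge\lambda$. For $\ell_I\ge1$, Eq. (16) gives

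$$
\Phi_I(z)\,w_I=z\Sigma,\qquad\Phi_I(z)=z+2qf^2-\frac{4f^2e}{z-2r},
$$

where the last term is absent for $\ell_I=1$. The imaginary part of $\Phi_I$ has the sign of $\operatorname{Im}z$.

For real $z\ge\lambda_I$ we claim that $\Phi_I>0$. This is clear for $\ell_I=1$. For $\ell_I\ge2$ we have $\lambda_I-2r\ge4r/(q-1)$, the function $\Phi_I$ is increasing, and

$$
(\lambda_I-2r)\,\Phi_I(\lambda_I)=\lambda_I\big[\lambda_I-2r-2(q-2)f^2\big]>0 . \tag{17}
$$

The last step uses $q\le3$ and $r>f^2$.

For $\ell_I=0$, Eq. (16) gives instead

$$
w_I=\frac{z-2r}{z+2c_I}\,\Sigma=\Big[-\frac r{c_I}+\frac{qf^2}{c_I}\,\frac z{z+2c_I}\Big]\Sigma .
$$

If $\Sigma$ vanished, so would all the amplitudes in (16). Hence $\Sigma\neq0$. The definition (12) is equivalent to $(L+2)\Sigma+\sum_I(q_I-1)w_I=0$, which becomes

$$
\beta+z\Big[\sum_{\ell_I\ge1}\frac{q_I-1}{\Phi_I(z)}+\sum_{\ell_I=0}\frac{(q_I-1)q_If_I^2}{c_I(z+2c_I)}\Big]=0, \tag{18}
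$$

where

$$
\beta=L+2-\sum_{\ell_I=0}\Big(1+\frac{q_I\kappa}{c_I}\Big)\ \ge\ 2-\sum_I\frac{q_I\kappa}{c_I}\ >0
$$

by Eq. (7). For real $z\ge\lambda$, the left side of (18) is positive. For non-real $z$, divide by $z$. Every term then has a nonzero imaginary part of sign opposite to that of $\operatorname{Im}z$. Both cases are impossible, so $m^2$ is real and positive.

*Decoupled fields.* The scalar has $m^2=\lambda+V''(0)$. The remaining components of $B_I$ have $m^2=\lambda$, which vanishes only for harmonic forms on $K$.

Collecting the cases, all eigenvalues of $\mathcal M$ are real and positive, with the following exceptions. The average $\langle h_{\mu\nu}\rangle$ has $m^2=-2\kappa$. The axions, the Killing gauge fields, and the averages $\langle B_{I\mu}\rangle$ ($q_I=2$) and $\langle B_{I\mu\nu}\rangle$ ($q_I=3$) are massless.

### D. Linear decay

Let $\psi(t,y)$ satisfy the linearizations of (10), of $\Upsilon=0$, and of $\Omega_I=0$ for $q_I=2$, up to errors that we collectively denote by $\mathcal S$. Write $|\cdot|_k$ for Sobolev norms on $K$. We show that there are $k_0$ and $0<\sigma\le H/2$ such that

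$$
e^{\sigma t}\big(|(1-\Pi)\psi|_0+|\dot\psi|_0\big)\le C\Big(|(1-\Pi)\psi(0)|_{k_0}+|\dot\psi(0)|_{k_0}+\sup_{0\le t'\le t}e^{\sigma t'}|\mathcal S(t')|_{k_0}\Big). \tag{19}
$$

Set aside $\langle h_{\mu\nu}\rangle$, the axions, $\langle B_{I0}\rangle$ for $q_I=2$, and the Killing part of $h_{0n}$ together with its partner in $\omega_{I0}$. None of them enters Eqs. (13) for the other components.

On those other components, $\mathcal M+j(j+1)H^2$ has positive eigenvalues, because the massless fields that remain have $j=1$. Since $\mathcal M-\sum_I\Delta_I$ is of first order, $m^2\ge\lambda-C\sqrt{1+\lambda}$. The eigenvalues therefore have a positive lower bound. We can thus choose $\sigma$ so that all characteristic exponents of (14) on these components have real part at most $-3\sigma$.

On a joint eigenspace, write (14) as a first-order system with matrix $\mathsf A$, where $\|\mathsf A\|\le C(1+\lambda)$. The decomposition in Section IV C consists of copies of a bounded number of matrices of bounded size. (In the mixed sector, split $h$ into its gradient and transverse parts on each sphere.) Hence $\mathsf A$ is annihilated by a polynomial $\prod_{l=1}^p(z-z_l)$ whose roots are characteristic exponents and whose degree $p$ is independent of the eigenspace.

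Newton's interpolation formula now gives

$$
e^{t\mathsf A}=\sum_{l=0}^{p-1}d_l(t)\,(\mathsf A-z_1)\cdots(\mathsf A-z_l),\qquad|d_l(t)|\le\frac{t^l}{l!}e^{-3\sigma t},
$$

where the $d_l$ are divided differences of $e^{tz}$. This is the argument of Gel'fand and Shilov [18], and it allows Jordan blocks. It follows that $\|e^{t\mathsf A}\|\le C(1+\lambda)^pe^{-2\sigma t}$. Summing over the orthogonal eigenspaces and using Duhamel's formula proves (19) for these components, with $k_0=2p$.

We return to the components set aside, omitting the errors $\mathcal S$ from the formulas. In the average of (13a), the last term cancels the mass term of the spatial trace, and the spin term cancels that of the traceless part. The moduli therefore obey

$$
\mathcal T\langle h_{ij}\rangle=-2\langle\Sigma\rangle\delta_{ij},\qquad\mathcal T\theta_{IJ}=0 . \tag{20}
$$

Since $\langle\Sigma\rangle$ has already been estimated, their time derivatives decay as required.

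For the rest we use the gauge conditions. Averaging them, and projecting $\Upsilon_n$ on a Killing vector $\xi$, gives

$$
\begin{aligned}
(\partial_t+6H)\langle h_{00}\rangle&=-\partial_t\Big\langle h_{ii}+\sum_Ih_I\Big\rangle, &\qquad (\partial_t+4H)\langle h_{0i}\rangle&=0,\\
(\partial_t+3H)\langle\xi^nh_{0n}\rangle&=-2f_I\langle\xi^nu_{In}\rangle, & (\partial_t+3H)\langle B_{I0}\rangle&=0 .
\end{aligned}\tag{21}
$$

Each equation is damped at a rate larger than $\sigma$, and each right side is already controlled. These quantities and their time derivatives therefore satisfy (19). Finally, the partner of the Killing mode obeys $(\mathcal T+2r_I)\omega_{I0}=-f_I\operatorname{curl}^\dagger h_{0\,\cdot}$, whose homogeneous solutions decay as $e^{-3Ht/2}$. This completes the proof of (19).

### E. Nonlinear evolution

The estimate (19) loses $k_0$ derivatives. We recover them from an energy estimate whose exponential rate does not depend on its order. We may assume that $k>k_0+2+(3+d)/2$, so that $\|\cdot\|_k$ controls $k_0+2$ derivatives pointwise.

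*Growth of high derivatives.* Suppose that $\|\Psi\|_k+\|\dot\Psi\|_k\le\epsilon_1$ with $\epsilon_1$ small, and define

$$
\mathcal E[\chi]=\int_{T^3\times K}\big(|\dot\chi|^2+\mathsf g^{AB}D_A\chi\cdot D_B\chi+|\chi|^2\big),
$$

using a positive definite norm on the components. If the wave operator on the left of (10) maps $\chi$ to $\mathcal R$, integration by parts gives $\dot{\mathcal E}\le C\mathcal E+C\|\mathcal R\|_0\,\mathcal E^{1/2}$.

We apply this to $\chi=\mathcal Z\Psi$, where $\mathcal Z$ is any product of at most $k_1\geq k$ operators chosen from the $\partial_i$ and the Lie derivatives along a basis of Killing vectors of $K$. Let $\mathcal E_{k_1}$ be the sum of these energies. The Killing vectors span every tangent space of $K$, so $\mathcal E_{k_1}^{1/2}$ is equivalent to $\|\Psi\|_{k_1}+\|\dot\Psi\|_{k_1}+\|D\Psi\|_{k_1}$.

Each $\mathcal Z$ commutes exactly with the linearization of (10). The linear part of $\mathcal N$ thus contributes at most $C\mathcal E[\chi]^{1/2}$ to $\|\mathcal R\|_0$, with $C$ independent of $\mathcal Z$. All other contributions are at least quadratic in $\Psi$. Since $a\ge1$, the Moser product and commutator inequalities bound them by $C_{k_1}\epsilon_1\mathcal E_{k_1}^{1/2}$.

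Therefore $\dot{\mathcal E}_{k_1}\le(C+C_{k_1}\epsilon_1)\mathcal E_{k_1}$. As long as $C_{k_1}\epsilon_1\le1$,

$$
\mathcal E_{k_1}^{1/2}(t)\le C_{k_1}\,\epsilon\,e^{\Theta t},\qquad\text{with }\Theta\geq H\text{ independent of }k_1 . \tag{22}
$$

We now fix $k_1$ so large that

$$
\frac k{k_1}(\sigma+\Theta)\le\frac\sigma2 . \tag{23}
$$

From here on, constants may depend on $k_1$.

*Decay of low derivatives.* Let $X=((1-\Pi)\Psi,\dot\Psi)$, and suppose that on an interval $[0,T_*)$

$$
\|X(t)\|_k\le\sqrt\epsilon\;e^{-\sigma t/2}. \tag{24}
$$

For small $\epsilon$ this holds initially. Integrating $\Pi\dot\Psi$ shows that $\|\Psi\|_k+\|\dot\Psi\|_k\le C\sqrt\epsilon$, so (22) applies. Take the geometric mean of these two bounds, giving (22) the weight $\nu=H/2\Theta$. Since $\sigma\le H/2$, we obtain

$$
a^{-1}\big(\|\Psi\|_k+\|\dot\Psi\|_k\big)\le C\epsilon^{(1+\nu)/2}e^{-\sigma t}. \tag{25}
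$$

Fix a time $T<T_*$ and a point $x\in T^3$. Freeze the moduli at their values there, $\vartheta=\Pi\Psi(T,x)$, and put $\psi(t,y)=\Psi(t,x,y)-\vartheta$. Integrating (24) backward from $T$ shows that, for $t\le T$, both $\psi$ and $\dot\psi$ are $O(\sqrt\epsilon\,e^{-\sigma t/2})$ in $C^{k_0+2}(K)$.

In Eq. (10) and in the gauge conditions, every $x$-derivative carries a factor $a^{-1}$. By (25), the terms containing one are $O(\epsilon^{(1+\nu)/2}e^{-\sigma t})$ in $|\cdot|_{k_0}$. The other terms form a system on $K$ that is solved exactly by $\vartheta$. We expand it about $\vartheta$. The remainder is quadratic in $\psi$, $\dot\psi$ and their internal derivatives, so it is $O(\epsilon e^{-\sigma t})$.

By the symmetry noted in Section IV A, the linearization about $\vartheta$ becomes the linearization about zero after a constant linear transformation of the indices $i,j$. This transformation is close to the identity and commutes with $\Pi$. We can therefore apply (19), with $|\mathcal S|_{k_0}\le C\epsilon^{(1+\nu)/2}e^{-\sigma t}$ and initial terms of order $\epsilon$. Evaluating at $t=T$ and integrating over $x$ gives

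$$
\|X(T)\|_0\le C\epsilon^{(1+\nu)/2}e^{-\sigma T}.
$$

Interpolating with (22) and using (23), we find

$$
\|X(T)\|_k\le C\|X(T)\|_0^{1-k/k_1}\|X(T)\|_{k_1}^{k/k_1}\le C\epsilon^{\nu/2}\,\sqrt\epsilon\;e^{-\sigma T/2}. \tag{26}
$$

The constant is independent of $T$, $T_*$ and $a_0$. If $C\epsilon_0^{\nu/2}\le\frac12$, this strictly improves (24). Since (22) prevents blow-up in finite time, the solution exists and satisfies (24) for all $t\ge0$.

*Late times.* Because $\Pi\dot\Psi$ decays exponentially, the moduli converge at the same rate. Setting $\gamma_{ij}=\delta_{ij}+\lim_{t\to\infty}\langle h_{ij}\rangle$ gives Eq. (8). The axions enter $F_I$ only through $\dot\theta_{IJ}$ and $a^{-1}\partial_i\theta_{IJ}$, both of which decay.

Finally, consider a future-directed causal geodesic with affine tangent $p^M$. Its frame components are bounded by $Cp^0$, and $p^0\,dp^0/dt=p^Mp^N\nabla_M\nabla_Nt$. Up to $O(e^{-\sigma t/2})$, the only components of $\nabla_M\nabla_Nt$ are $-H\gamma_{ij}$, which are negative definite. Hence $d\log p^0/dt\le Ce^{-\sigma t/2}$, and $p^0$ is bounded. The spatial slices are compact, so the geodesic reaches every value of $t$, and its affine length is infinite. This proves the theorem. ∎

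## V. End of Inflation and Radion Stabilization

The expansion in (4) never stops. To describe a finite stage of inflation, we let $H$ be the small Hubble rate of the final vacuum and let $V(\phi)$ supply the inflationary energy. Assume that $\phi V'>0$ for $\phi\ne0$ and that $V\to\infty$ as $|\phi|\to\infty$.

For a spatially flat homogeneous solution of (6), let $\mathcal H$ be the Einstein-frame Hubble rate, and let dots refer to Einstein-frame time. Then

$$
6\mathcal H^2=\mathcal K+U+2e^{-v_{\rm tot}}V,\qquad -2\dot{\mathcal H}=\mathcal K\equiv\sum_I\frac{\dot v_I^2}{q_I}+\frac12\dot v_{\rm tot}^2+\dot\phi^2 . \tag{27}
$$

By Eq. (7), there is a ball $|v|\le\rho$ in which $v=0$ is the minimum and the only critical point of $U$. Let $U_\rho>2\kappa$ be the least value of $U$ on its boundary. Consider any expanding solution that starts inside the ball with $6\mathcal H^2<U_\rho$.

Since $\mathcal H$ cannot increase, the radions never reach the boundary and the orbit is bounded. LaSalle's invariance principle then gives $v,\phi,\mathcal K\to0$ and $\mathcal H\to H$. On a sufficiently late slice, the data are within $\epsilon_0/2$ of those of (4), with $a_0$ equal to the scale factor on that slice. Here we use that $\epsilon_0$ is independent of $a_0$.

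By Cauchy stability, all sufficiently close inhomogeneous data follow the homogeneous solution up to that slice and arrive within $\epsilon_0$ of (4). The theorem applies from then on. Thus *every such homogeneous solution has an open neighborhood of initial data, with the same fluxes and no symmetry, whose developments are future complete and whose internal geometry converges exponentially to $G$.*

These solutions include arbitrarily long inflationary stages. Suppose that $V_0\le V\le2V_0$ on an interval of positive $\phi$ of length $\Delta\phi$, with $2\kappa+4V_0<U_\rho$. Release the fields from rest at its upper end, with $v=0$. Until $\phi$ reaches the lower end, Eq. (27) shows that $\mathcal H^2$ falls by at most a factor $2e^{\sqrt L\rho}$. Using $\dot\phi^2\le-2\dot{\mathcal H}$ and the Cauchy-Schwarz inequality, the number of e-folds in this period obeys

$$
N_e\ge\frac{(\Delta\phi)^2}{\log2+\sqrt L\,\rho}. \tag{28}
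$$

The barrier $U_\rho$ stays bounded away from zero as $H\to0$ at fixed radii. We may therefore take $V_0\gg\kappa$, so that the final expansion rate is far below the inflationary one.

## VI. Two Examples

The simplest case is $K=S^2$, which is six-dimensional Einstein-Maxwell theory with a cosmological constant. As in [1], a single $d$-form wraps the whole internal space. Equation (7) reduces to $f^2>2\kappa$, that is,

$$
Hb<\tfrac13 .
$$

For $\ell=0$, Eq. (18) gives the radion mass $m^2=b^{-2}-9H^2$, in agreement with the known linear threshold [4,7]. Thus $dS_4\times S^2$ is a nonlinear attractor for $Hb<1/3$ and is unstable for $Hb>1/3$.

Next take $d=6$, the value chosen in [1]. A six-sphere wrapped by a single closed form is linearly unstable [4,6], so we use three two-spheres of equal radius $b$. Equation (7) becomes $f^2>4\kappa$, or

$$
H^2b^2<\tfrac1{15}.
$$

The radius of the extra dimensions may thus be as large as a quarter of the Hubble radius. There are no axions in either example, so $\gamma_{ij}$ is the only modulus. The initial size of the torus is arbitrary, and all nine dimensions may start with comparable lengths.

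## VII. Summary and Conclusions

For every $d\ge2$, gravity coupled to ordinary form fields has an open set of initial data that evolve into three inflating and $d$ static dimensions. Where Ref. [1] found attractors among homogeneous fields, the present solutions attract all sufficiently small perturbations at fixed flux, under the full nonlinear equations and without violating the null energy condition. For products of two- and three-spheres, the Hessian of the radion potential decides the stability of the entire Kaluza-Klein tower whenever it is nondegenerate.

The result has limits. It is classical, so it does not exclude tunneling, and we have not computed a primordial spectrum or the transfer of energy to matter. The basin of attraction is open, but we have not estimated its size, and in Section V that size may depend on the duration of inflation. Finally, the number of large dimensions is set by the topology and the fluxes, much as it is set by the rank and orientation of the form in [1]. Whether dynamics can also select these remains open.
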